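\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathbf G}
\newcommand{\M}{\mathbf M}
\newcommand{\g}{\mathfrak g}
\newcommand{\A}{\mathcal A}
\newcommand{\Ab}{\overline{\mathcal A}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\zar}{\mathrm{Zar}}
\newcommand{\seff}{s_{\mathrm{Eff}}}
\newcommand{\smov}{s_{\mathrm{Mov}}}

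\title[Conormal quadrics and the moving slope]{Conormal quadrics on Siegel modular varieties and the moving slope of $\mathcal A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the gradient of a Siegel modular form is an invertible matrix at the general point of every reduced component of its divisor. This was the missing hypothesis in the bounds of Grushevsky, Ibukiyama, Mondello and Salvati Manni for the moving slope of $\A_g$. We deduce their conjectural bound $43/6$ for $g=6$, and show that for every $g$ the moving slope is at most $1+4/g^2$ times the effective slope. The proof rests on a dimension bound for isotropic cones in the cotangent bundle of any simple Shimura variety. The quadrics through canonical curves show that this bound is attained.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
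Let $g\geqslant 2$, let $\HH_g$ be the Siegel upper half-space, and let $\Ab_g$ be the perfect cone compactification of $\A_g=\Sp_{2g}(\Z)\backslash\HH_g$. The Hodge class $\lambda$ and the boundary divisor $\delta$ form a basis of its rational Picard group. A non-zero Siegel modular form $F$ of weight $a$ that vanishes to order $b$ along $\delta$ defines an effective divisor $(F)$ of class $a\lambda-b\delta$. It is a cusp form when $b>0$, and $a/b$ is then called the \emph{slope} of the form, or of the class.

The \emph{effective slope} $\seff(\Ab_g)$ is the infimum of the slopes of cusp forms. The \emph{moving slope} $\smov(\Ab_g)$ is the infimum of the slopes of effective divisors whose linear system has no fixed component. The first governs the Kodaira dimension of $\A_g$, and the second constrains the rational maps from $\A_g$ to other varieties. The effective slope is known for $g\leqslant 5$ (see \cite{fgsv}, and \cite{tai,bg} for large $g$). The moving slope is known only for $g\leqslant 4$.

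Clearly $\seff\leqslant\smov$. Grushevsky, Ibukiyama, Mondello and Salvati Manni \cite{gims} found a way to obtain an inequality in the other direction. Let $\partial F$ be the symmetric $g\times g$ matrix of functions on $\HH_g$ defined by $dF=\tr(\partial F\,d\tau)$. Starting from a cusp form $F$, they construct a modular form of weight $ga+2$ that agrees with $\det\partial F$ on $\{F=0\}$. It leads to the inequality
\begin{equation}\label{eq:gims}
\smov(\Ab_g)\leqslant \frac ab+\frac{2}{gb},
\end{equation}
provided that $F$ satisfies the condition
\begin{equation}\tag{$\star$}\label{star}
\det\partial F\not\equiv 0\quad\text{on each irreducible component of }\{F=0\}.
\end{equation}
They check \eqref{star} for the theta-null and Andreotti--Mayer divisors, which suffices for $g\leqslant5$. For $g=6$ there is a cusp form of class $14\lambda-2\delta$ \cite{dss}. Condition \eqref{star} was left open for it, and the resulting bound $\smov(\Ab_6)\leqslant 43/6$ is stated in \cite{gims} as conjectural. There are two difficulties in going further.
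\begin{enumerate}
\item The known cases rely on the heat equation, which turns \eqref{star} into a statement on singularities of theta divisors. An arbitrary form has no such interpretation, and for $g\geqslant6$ no form of minimal slope has been identified.
\item There is no local reason for \eqref{star} to hold. If a function on $\HH_g$ depends only on the upper left $r\times r$ block of $\tau$, then its gradient has rank at most $r$ everywhere.
\end{enumerate}
The divisor of a form satisfying \eqref{star} is necessarily reduced, and $\partial F$ then spans its conormal line at a general point. We are thus led to the following.

\begin{question}\label{q}\leavevmode
\begin{itemize}
\item Does \eqref{star} hold for every Siegel modular form with reduced divisor?
\item For an algebraic subvariety of $\A_g$ of any codimension, how many conormal vectors of a given rank can there be?
\end{itemize}
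\end{question}

\subsection{A bound for isotropic cones}
We answer the first question in full, and the second one for Hodge generic subvarieties. Both answers come from a statement about general Shimura varieties.

Let $(\G,\Omega)$ be a connected Shimura datum with $\G$ adjoint and $\Q$-simple. Let $\Gamma\subset\G(\Q)^+$ be a torsion-free arithmetic subgroup, and put $S=\Gamma\backslash\Omega$ and $n=\dim S$. An irreducible subvariety of $S$ is \emph{Hodge generic} if no special subvariety other than $S$ contains it. For $x\in\Omega$, let $P_x\subset\G(\C)$ be the stabilizer of $x$ in the compact dual $\check\Omega$. For $\xi\in T_x^*\Omega$ put
\[
d(\xi)=\dim P_x\cdot\xi .
\]
The function $d$ is $\Gamma$-invariant, so it descends to $T^*S$.

\begin{definition}
An \emph{isotropic cone} is an irreducible locally closed algebraic subvariety $\Lambda\subset T^*S$ that is stable under fibrewise multiplication by $\C^*$, is not contained in the zero section, and on whose smooth locus the canonical symplectic form vanishes. Its \emph{support} is the Zariski closure of its image in $S$. We set $d(\Lambda)=\max_{\xi\in\Lambda}d(\xi)$.
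\end{definition}

Linear algebra gives $\dim\Lambda\leqslant n$. For analytic germs nothing better is true, even when $d(\Lambda)$ is small, as the hypersurfaces in (2) show. For algebraic cones we prove:

\begin{theorem}\label{main}
Every isotropic cone $\Lambda\subset T^*S$ with Hodge generic support satisfies
\[
\dim\Lambda\leqslant d(\Lambda).
\]
\end{theorem}

When $\Omega=\HH_g$, a cotangent vector is a symmetric matrix, well defined up to congruence. We call it a \emph{quadric}. Theorem \ref{main} then gives the following.

\begin{theorem}\label{siegel}
Let $g\geqslant2$, let $\Gamma\subset\Sp_{2g}(\Z)$ be torsion-free of finite index, and let $X\subset\Gamma\backslash\HH_g$ be an irreducible closed algebraic subvariety of codimension $c\geqslant1$. Let $x$ be a general point of $X$.
\begin{itemize}
\item[$(a)$] If $X$ is Hodge generic, then for $0\leqslant k\leqslant g$ the quadrics of corank at least $k$ in the conormal space $N^*_xX$ form a cone of dimension
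\[
\max\Big\{0,\ c-\binom{k+1}{2}\Big\}.
\]
In particular the general element of $N^*_xX$ is non-degenerate.
\item[$(b)$] If $c=1$, then $N^*_xX$ is spanned by a non-degenerate quadric, whether or not $X$ is Hodge generic.
\end{itemize}
Consequently \eqref{star} holds for every Siegel modular form, on any subgroup of finite index of $\Sp_{2g}(\Z)$, whose divisor in $\HH_g$ is reduced.
\end{theorem}

The bounds of \cite{gims} thereby become unconditional.

\begin{theorem}\label{slope}
Let $g\geqslant2$.
\begin{itemize}
\item[$(a)$] Inequality \eqref{eq:gims} holds for every cusp form on $\Sp_{2g}(\Z)$ of class $a\lambda-b\delta$ whose divisor in $\HH_g$ is reduced.
\item[$(b)$] One has
\[
\seff(\Ab_g)\leqslant\smov(\Ab_g)\leqslant\Big(1+\frac4{g^2}\Big)\seff(\Ab_g).
\]
\item[$(c)$] One has $\smov(\Ab_6)\leqslant 43/6$.
\end{itemize}
\end{theorem}

To prove Theorem \ref{main} we lift $\Lambda$ locally to $T^*\Omega$ and apply the moment map. Isotropy bounds the rank of this map by $d(\Lambda)$. If $\Lambda$ were too large, the fibres would therefore have positive dimension. They would project to atypical intersections through the general point of the support, which the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{mpt} rules out.

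The first step is a form of the classical method of characteristics. Its analogue in abelian varieties is the fact that a subvariety with degenerate Gauss map is ruled by translates of a subtorus \cite[\S4]{gh}. The Ax--Schanuel theorem has been used to control the rank of Betti maps by Gao \cite{gao}, and together with a Lagrangian condition by Bakker \cite{bakker}. It also underlies the dimension bounds derived from horizontality in \cite{khelifa} and from compactness in \cite{gmst}.

\subsection{Sharpness}
Theorem \ref{main} needs the hypothesis on the support. The non-zero conormal quadrics of $\HH_1\times\HH_{g-1}\subset\HH_g$ have rank $2$, so they give an isotropic cone with $\dim\Lambda=\binom{g+1}2$ and $d(\Lambda)=2g-1$. This violates the bound for $g\geqslant3$. For Hodge generic supports, the bound is attained in a classical example.

\begin{proposition}\label{sharp}
Let $4\leqslant r\leqslant g$. Among the quadrics containing canonical curves of genus $g$ there is an isotropic cone $\Lambda_r$, supported on the Jacobian locus, whose general element has rank $r$ and which satisfies $\dim\Lambda_r=d(\Lambda_r)$.
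\end{proposition}

As for the slopes, \eqref{eq:gims} is an equality for the form of minimal slope when $g=3$ and $g=4$ \cite[Cor.~C]{gims}. We do not determine $\smov(\Ab_g)$ for any $g\geqslant5$.

\subsection{Notations}
\begin{itemize}
\item \emph{Varieties:} Varieties and dimensions are complex. A property holds at a \emph{general} point if it holds on a dense Zariski open set. Submanifolds are complex and locally closed. The Zariski closure of a subset $A$ of $\check\Omega$ or of $S$ is written $A^\zar$.
\item \emph{Groups:} Bold letters denote algebraic groups over $\Q$. We put $G=\G(\C)$ and write $\g$ for its Lie algebra.
\item \emph{Maps:} We write $\pi:\Omega\to S$ for the uniformization, and $p:T^*\check\Omega\to\check\Omega$ and $q:T^*S\to S$ for the projections. The canonical symplectic form of a cotangent bundle is $\omega$.
\end{itemize}

\section{Moment maps and the dimension of isotropic cones}
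In this section we prove Theorem \ref{main}, with $(\G,\Omega)$, $\Gamma$ and $S$ as in the introduction. The manifold $T^*\Omega$ is open in $T^*\check\Omega$, and the covering $T^*\Omega\to T^*S$ preserves $\omega$.

\subsection{Orbits in the cotangent bundle}
A point $x\in\Omega$ defines a grading
\[
\g=\g^{-1}\oplus\g^0\oplus\g^1
\]
for which $P_x$ has Lie algebra $\g^0\oplus\g^1$. The unipotent radical of $P_x$ is abelian, so $P_x$ has finitely many orbits on $T_x^*\check\Omega\cong\g^1$ \cite{rrs}. Hence $G$ has finitely many orbits on $T^*\check\Omega$. In the Siegel case this is just the classification of quadrics by their rank.

For $u\in\g$, write $u_y$ for the value at a point $y$ of the vector field that $u$ induces on $\check\Omega$ or on $T^*\check\Omega$. The \emph{moment map} is
\[
\mu:T^*\check\Omega\longrightarrow\g^*,\qquad \mu(\xi)(u)=\xi(u_{p(\xi)}).
\]
It is algebraic and $G$-equivariant. It identifies $T_x^*\check\Omega$ with the annihilator of $\g^0\oplus\g^1$, so that $(p,\mu)$ embeds $T^*\check\Omega$ as a subbundle of $\check\Omega\times\g^*$. With a suitable sign convention for $\omega$, one has \cite[\S1.4]{cg}
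\begin{equation}\label{eq:moment}
\omega(u_\xi,v_\xi)=\mu(\xi)([u,v])\qquad(u,v\in\g,\ \xi\in T^*\check\Omega).
\end{equation}

\begin{lemma}\label{orbit}
Let $\xi\in T_x^*\Omega$, let $R=G\cdot\xi$, and put $d=d(\xi)$.
\begin{itemize}
\item[$(i)$] The non-empty fibres of $\mu|_R$ are smooth of dimension $n-d$, and $p$ embeds each of them in $\check\Omega$.
\item[$(ii)$] If $B\subset R$ is a submanifold on which $\omega$ vanishes, then the differential of $\mu|_B$ has rank at most $d$ at every point.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\ell=\mu(\xi)$ and let $O=G\cdot\ell=\mu(R)$ be its coadjoint orbit. We first show that $\dim O=2d$, which is a special case of a result of Kostant and Rallis \cite{kr}.

Consider the alternating form $\beta(u,v)=\ell([u,v])$ on $\g$. The tangent space to $O$ at $\ell$ is $\{\beta(u,\cdot):u\in\g\}$, and the tangent space to $P_x\cdot\ell$ is $\{\beta(u,\cdot):u\in\g^0\oplus\g^1\}$. Since $\ell$ kills $\g^0\oplus\g^1$, the form $\beta$ vanishes on $\g^i\times\g^j$ unless $\{i,j\}=\{0,-1\}$. If $e$ is the rank of the pairing $\beta:\g^0\times\g^{-1}\to\C$, the two tangent spaces thus have dimensions $2e$ and $e$. As $\mu$ is injective on $T_x^*\check\Omega$, we have $e=\dim P_x\cdot\xi=d$.

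The orbit $R$ fibres over $\check\Omega$ with fibre $P_x\cdot\xi$, so $\dim R=n+d$. The map $R\to O$ is an equivariant map of homogeneous spaces. Its fibres are therefore smooth of dimension $n+d-2d=n-d$. They embed in $\check\Omega$ because $(p,\mu)$ is an embedding. This proves $(i)$.

The tangent spaces of $R$ are spanned by the vector fields coming from $\g$. So \eqref{eq:moment} says that $\omega|_R$ is the pull-back under $\mu$ of the Kirillov--Kostant symplectic form of $O$. The differential of $\mu$ therefore maps each tangent space of $B$ onto an isotropic subspace of a symplectic space of dimension $2d$. This proves $(ii)$.
\end{proof}

\subsection{A criterion for lying in a special subvariety}
We recall some definitions, for which we refer to \cite{moonen}. The \emph{special} subvarieties of $S$ are the sets $\pi(\Omega_M)$, where $(\M,\Omega_M)$ is a connected Shimura subdatum of $(\G,\Omega)$. They are closed, irreducible and algebraic, and there are countably many of them. Each $\Omega_M$ is a closed, connected, totally geodesic submanifold of $\Omega$. The \emph{weakly special} subvarieties are the sets $\pi(\Omega_1\times\{x_2\})$, where
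\[
(\M^{\mathrm{ad}},\Omega_M)=(\M_1,\Omega_1)\times(\M_2,\Omega_2)
\]
is a decomposition of the adjoint of a subdatum and $x_2\in\Omega_2$.

\begin{theorem}[{\cite[Thm.~1.1]{mpt}}]\label{as}
Let $W\subset\check\Omega\times S$ be an irreducible closed algebraic subvariety, and let $U$ be an irreducible analytic component of the intersection of $W$ with the graph of $\pi$. If $\dim W<\dim U+n$, then the projection of $U$ to $S$ is contained in a weakly special subvariety other than $S$.
\end{theorem}

The next statement is the only place where we use that $\G$ is $\Q$-simple.

\begin{proposition}\label{criterion}
Let $A\subset\Omega$ be a connected submanifold of positive dimension such that
\[
\dim A^\zar+\dim\pi(A)^\zar<\dim A+n.
\]
Then $\pi(A)$ is contained in a special subvariety other than $S$.
\end{proposition}

\begin{proof}
The variety $W=A^\zar\times\pi(A)^\zar$ is irreducible. Its intersection with the graph of $\pi$ has a component $U$ containing the graph of $\pi|_A$, and $\dim U\geqslant\dim A$. By Theorem \ref{as}, the set $\pi(A)$ lies in a weakly special subvariety $Z=\pi(\Omega_1\times\{x_2\})\neq S$. Note that $\dim Z\geqslant\dim A>0$. Let $(\M,\Omega_M)$ be the subdatum from which $Z$ arises. If $\Omega_M\neq\Omega$, then $\pi(\Omega_M)$ is a special subvariety of dimension less than $n$ containing $\pi(A)$, and we are done.

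Suppose that $\Omega_M=\Omega$. The Lie algebra of $\M(\C)$ then contains $\g^{-1}$ and $\g^1$. So it contains the non-zero ideal $\g^{-1}\oplus[\g^{-1},\g^1]\oplus\g^1$, and hence one of the simple factors of $\g$. It is defined over $\Q$, and the Galois group permutes the simple factors transitively, so $\M=\G$. Since $\G$ is $\Q$-simple, one of $\M_1$ and $\M_2$ is trivial. Then $Z$ is a point or all of $S$, a contradiction.
\end{proof}

\subsection{The dimension bound}
\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the support of $\Lambda$. The complement of the zero section is dense in $\Lambda$, and its fibres over $X$ are unions of one-dimensional $\C^*$-orbits. Hence
\begin{equation}\label{eq:cone}
\dim X\leqslant\dim\Lambda-1.
\end{equation}
We assume that $\dim\Lambda>d(\Lambda)$ and show that $X$ is not Hodge generic.

Choose a non-empty connected open subset of the smooth locus of $\Lambda$, in the analytic topology, that lifts isomorphically to a submanifold $B\subset T^*\Omega$. Among the finitely many $G$-orbits that meet $B$, let $R$ be one of largest dimension. The closures of the others are disjoint from $R$, so $B\cap R$ is open in $B$. After shrinking $B$, we may assume that $B\subset R$ and that $\mu|_B$ has constant rank. Let $d$ be the common value of $d(\xi)$ for $\xi\in B$. Then $d\leqslant d(\Lambda)<\dim\Lambda$, and $\mu|_B$ has rank at most $d$ by Lemma \ref{orbit}$(ii)$.

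Fix $\xi\in B$, and let $\Phi$ be the connected component through $\xi$ of the fibre of $\mu|_B$. It is a submanifold of dimension at least $\dim\Lambda-d$. By Lemma \ref{orbit}$(i)$, the set $A=p(\Phi)$ is a connected submanifold of $\Omega$ with
\[
\dim A\geqslant\dim\Lambda-d>0,\qquad \dim A^\zar\leqslant n-d .
\]
Moreover $\pi(A)\subset X$. Using \eqref{eq:cone} we find
\[
\dim A^\zar+\dim\pi(A)^\zar\leqslant(n-d)+(\dim\Lambda-1)<\dim A+n .
\]
By Proposition \ref{criterion}, the point $\pi(p(\xi))$ lies on a special subvariety $Z\neq S$.

This holds for every $\xi\in B$. The connected manifold $B$ is therefore the union of the countably many closed analytic subsets $B\cap(\pi\circ p)^{-1}(Z)$, with $Z\neq S$ special. By Baire's theorem one of them has an interior point, and so equals $B$. The image of $B$ is Zariski dense in $\Lambda$, so $\Lambda\subset q^{-1}(Z)$ for this $Z$. Thus $X\subset Z$, as claimed.
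\end{proof}

\section{The bound for Siegel modular varieties}
We now deduce Theorems \ref{siegel} and \ref{slope}. Take $\G=\mathbf{PGSp}_{2g}$ and $\Omega=\HH_g$, so that $n=\binom{g+1}2$ and $\check\Omega$ is the Lagrangian Grassmannian. Let $\Gamma\subset\Sp_{2g}(\Z)$ be torsion-free of finite index, and put $S=\Gamma\backslash\HH_g$.

\subsection{Conormal quadrics}
We identify a symmetric matrix $Q$ with the cotangent vector $\tr(Q\,d\tau)$. A complex symplectic matrix $\gamma$ with lower blocks $C$ and $D$ satisfies
\[
d(\gamma\tau)={}^t(C\tau+D)^{-1}\,d\tau\,(C\tau+D)^{-1}
\]
wherever $C\tau+D$ is invertible. So $G$ preserves the rank of cotangent vectors, and $P_\tau$ acts on $T^*_\tau\HH_g$ by congruence through all of $\mathrm{GL}_g(\C)$. The symmetric matrices of corank $k$ form a single congruence class, of codimension $\binom{k+1}2$. Therefore
\begin{equation}\label{eq:rank}
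d(Q)=n-\binom{k+1}{2}\qquad\text{if $Q$ has corank $k$.}
\end{equation}
Rank conditions are algebraic on $T^*S$, because the Kodaira--Spencer isomorphism of $T^*S$ with the symmetric square of the Hodge bundle is algebraic.

\begin{proof}[Proof of Theorem \ref{siegel}(a)]
Let $N^*X\subset T^*S$ be the conormal bundle of the smooth locus of $X$. It is a Lagrangian submanifold. Let $\Sigma_k\subset N^*X$ be the closed algebraic subset of quadrics of corank at least $k$. Its fibre $\Sigma_{k,x}$ over $x$ is the intersection, in $T_x^*S$, of a linear subspace of dimension $c$ with an irreducible closed cone of codimension $\binom{k+1}2$. It contains $0$, so it has dimension at least $\max\{0,c-\binom{k+1}2\}$.

Conversely, let $\Lambda$ be an irreducible component of $\Sigma_k$ that dominates $X$ and is not the zero section. It is stable under the connected group $\C^*$, and it is isotropic because it lies in $N^*X$. So it is an isotropic cone with support $X$. Theorem \ref{main} and \eqref{eq:rank} give $\dim\Lambda\leqslant n-\binom{k+1}2$. As $\dim X=n-c$, the general fibre of $\Lambda\to X$ has dimension at most $c-\binom{k+1}2$. For general $x$, the cone $\Sigma_{k,x}$ is the union of $\{0\}$ and of finitely many such fibres, and the formula follows.

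For $k=1$ we get $\dim\Sigma_{1,x}=c-1$, which is the last assertion.
\end{proof}

\subsection{The case of divisors}
A prime divisor that is not Hodge generic is itself special. Such divisors are handled by a direct computation.

\begin{lemma}\label{geodesic}
Let $Y\subset\HH_g$ be a closed, connected, totally geodesic submanifold of codimension one. Then every non-zero conormal quadric of $Y$ is non-degenerate.
\end{lemma}

\begin{proof}
Suppose that $Q\neq0$ is a degenerate conormal quadric. Using $\Sp_{2g}(\R)$, we may assume that it is attached to the point $iI$. The Cayley transform $w=(\tau-iI)(\tau+iI)^{-1}$ is induced by an element of $G$, so it preserves ranks. We may thus work at the origin of the bounded domain
\[
\mathbb D_g=\{w={}^tw:\ I-w\overline w>0\}.
\]
The unitary group $\mathrm U(g)$ acts on $\mathbb D_g$ by congruence. By the Autonne--Takagi factorization, we may assume that $Q=\mathrm{diag}(q_1,\dots,q_g)$ with $q_1>0$ and $q_g=0$. The tangent space of $Y$ at $0$ is $T=\{w:\tr(Qw)=0\}$.

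We claim that $Y\subset T$. For $|\zeta|=1$, the isometry $w\mapsto\zeta w$ fixes $0$ and preserves $T$, so it preserves $Y=\exp_0(T)$. Fix $w\in Y$. The set of $\zeta$ with $\zeta w\in Y$ is a closed analytic subset of the disc $\{\zeta:\zeta w\in\mathbb D_g\}$, and it contains the unit circle. So it is the whole disc, and differentiating at $\zeta=0$ gives $w\in T$.

Let $E_{ij}$ be the elementary matrices and put $Z=E_{1g}+E_{g1}+E_{gg}$. Then $\tr(QZ)=q_g=0$, so $Z\in T$. Since $Z$ is real and symmetric, the geodesic through $0$ with tangent vector $Z$ is the Cayley transform of $t\mapsto i\exp(2tZ)$, namely
\[
t\longmapsto\tanh(tZ)=tZ-\tfrac13t^3Z^3+\cdots .
\]
It lies in $Y$, hence in $T$, and so $\tr(QZ^3)=0$. But
\[
Z^3=E_{11}+2E_{1g}+2E_{g1}+3E_{gg},
\]
which gives $\tr(QZ^3)=q_1>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{siegel}(b) and of \eqref{star}]
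Let $X\subset S$ be a prime divisor. If $X$ is Hodge generic, we apply $(a)$. Otherwise $X$ lies in a special subvariety $\pi(\Omega_M)\neq S$, and equals it for dimension reasons. Then $\Omega_M$ has codimension one, and Lemma \ref{geodesic} applies to it. At a smooth point $\pi(y)$ of $X$, with $y\in\Omega_M$, the conormal line of $X$ is that of $\Omega_M$ at $y$. This proves $(b)$.

Now let $F$ be a modular form on a subgroup of finite index, with reduced divisor in $\HH_g$. Passing to a smaller group $\Gamma$, we may assume that it is torsion-free. The zero locus of $F$ in $S$ is then an algebraic divisor. Let $Y$ be an irreducible component of $\{F=0\}\subset\HH_g$. As the divisor is reduced, $dF$ is non-zero at some point of $Y$. Near this point, $\pi$ identifies $Y$ with an analytically open subset of the smooth locus of a prime divisor $X\subset S$, and $\partial F$ spans the conormal line. This open subset meets every dense Zariski open subset of $X$. By $(b)$, the function $\det\partial F$ does not vanish identically on it.
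\end{proof}

\subsection{The moving slope}
In this subsection all modular forms are on $\Sp_{2g}(\Z)$. We use the following construction.

\begin{theorem}[{\cite[Thm.~A]{gims}}]\label{operator}
Let $g\geqslant2$, and let $F$ be a modular form of weight $a\geqslant g/2$ that vanishes to order $b$ along $\delta$. There is a modular form $\mathfrak D(F)$ of weight $ga+2$ that vanishes to order at least $gb$ along $\delta$ and coincides with $\det\partial F$ on $\{F=0\}$.
\end{theorem}

We also need three known facts.
\begin{itemize}
\item[(F1)] A non-zero cusp form has weight at least $g/2$. Indeed, the Fourier coefficients of a form of smaller weight are supported on singular matrices \cite{resnikoff}, \cite[Anhang IV]{freitag}, while those of a cusp form are supported on positive definite ones.
\item[(F2)] For $g\geqslant3$, each prime divisor of $\A_g$ is the zero locus of a modular form whose divisor in $\HH_g$ is reduced. Every non-zero modular form is, up to a constant, a product of such \emph{prime} forms. See \cite{stabile,tsuyumine} and \cite[\S2]{gims}.
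\item[(F3)] For $g=6$ there is a cusp form of class $14\lambda-2\delta$ \cite{dss}, and it is prime \cite[Cor.~E]{gims}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{slope}]
$(a)$ Let $F$ be a cusp form as in the statement. By (F1) we can apply Theorem \ref{operator}; put $F'=\mathfrak D(F)$. By Theorem \ref{siegel}, the form $F$ satisfies \eqref{star}. So $F'$ is non-zero, and $(F)$ and $(F')$ have no common component. Let $b'\geqslant gb$ be the order of $F'$ along $\delta$.

The class $\lambda$ is ample on the Satake compactification. So for some $m\geqslant1$ there is a modular form $H$ of weight $2m$ that is not a cusp form and does not vanish identically on any component of $(F')$. The two effective divisors
\[
m(F')+m(b'-gb)\,\delta\qquad\text{and}\qquad mg\,(F)+(H)
\]
have no common component. They differ by the divisor of the rational function $F'^{\,m}/(F^{mg}H)$. Hence they span a pencil without fixed component, of class $m\big((ga+2)\lambda-gb\,\delta\big)$. Its slope is $\frac ab+\frac2{gb}$.

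$(b)$ The first inequality is clear. For $g=2$ the two slopes are $10$ and $12$ \cite[\S1]{gims}, so we may assume $g\geqslant3$. Weights and vanishing orders are additive in products. By (F2), every non-zero cusp form therefore has a prime factor that is a cusp form of no larger slope. So $\seff(\Ab_g)$ is the infimum of the slopes $a/b$ of prime cusp forms. For each of them, $(a)$ and (F1) give
\[
\smov(\Ab_g)\leqslant\Big(1+\frac2{ga}\Big)\frac ab\leqslant\Big(1+\frac4{g^2}\Big)\frac ab ,
\]
and we take the infimum.

$(c)$ The form in (F3) has reduced divisor by (F2). So $(a)$ gives
\[
\smov(\Ab_6)\leqslant 7+\frac2{12}=\frac{43}6.\qedhere
\]
\end{proof}

\begin{remark}
Theorem \ref{siegel}$(a)$ extends this method to base loci of any codimension. Let $V$ be a vector space of cusp forms of weight $a$, all vanishing to order at least $b$ along $\delta$. Suppose that they vanish on a Hodge generic subvariety $X\subsetneq S$, and that their differentials span $N_x^*X$ at a general point $x$. Then $\partial F$ is non-degenerate at $x$ for general $F\in V$, so $\mathfrak D(F)$ does not vanish identically on $X$. Thus the image of $X$ in $\A_g$ is not contained in the base locus of $(ga+2)\lambda-gb\,\delta$.
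\end{remark}

\section{Maximality of the cones of quadrics through canonical curves}
Let $g\geqslant4$, let $\Gamma$ be the principal congruence subgroup of level $3$, and let $X\subset S=\Gamma\backslash\HH_g$ be the closure of the locus of Jacobians. It is irreducible of dimension $3g-3$, so its codimension is $c=\binom{g-2}2$. The mapping class group surjects onto $\Sp_{2g}(\Z)$. Hence a very general Jacobian has Mumford--Tate group $\mathbf{GSp}_{2g}$, and $X$ is Hodge generic.

The codifferential of the Torelli map is the multiplication of holomorphic one-forms. So the conormal space of $X$ at the Jacobian of a general curve $C$ is
\[
I_2(C)=\ker\big(\Sym^2H^0(C,K_C)\to H^0(C,K_C^{\otimes2})\big),
\]
the space of quadrics containing the canonical model of $C$.

\begin{proof}[Proof of Proposition \ref{sharp}]
Put $k=g-r$, so that $0\leqslant k\leqslant g-4$ and
\[
c-\binom{k+1}2\geqslant\binom{g-2}2-\binom{g-3}2=g-3>0 .
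\]
Let $\Sigma_k\subset N^*X$ be the set of quadrics of corank at least $k$. By Theorem \ref{siegel}$(a)$, its general fibre over $X$ has dimension $c-\binom{k+1}2$. So $\Sigma_k$ has an irreducible component $\Lambda_r$ that dominates $X$ and has dimension
\[
\dim\Lambda_r=\dim X+c-\binom{k+1}2=n-\binom{k+1}2>\dim X .
\]
It is an isotropic cone with support $X$. By the same theorem, the general fibre of $\Sigma_{k+1}$ has smaller dimension than that of $\Lambda_r$. The general element of $\Lambda_r$ therefore has corank exactly $k$, and \eqref{eq:rank} gives $d(\Lambda_r)=n-\binom{k+1}2=\dim\Lambda_r$.
\end{proof}

\begin{remark}
For this particular $X$ the dimensions in Theorem \ref{siegel}$(a)$ were already known \cite{kad}, and they provide a check. In rank $3$ the theorem says that a general canonical curve lies on no such quadric, which also follows from the Gieseker--Petri theorem. In rank $4$ it gives a cone of dimension $g-3$. This matches the $(g-4)$-dimensional family of tangent cones at the double points of the theta divisor, studied by Andreotti and Mayer \cite{am}.
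\end{remark}

\end{document}
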